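\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\med}{\mathfrak{m}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Point source backscattering for sound speed and attenuation -- a global stability estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In pulse-echo imaging a transducer emits a short pulse, records the wave that comes back to it, and is then moved to a new position. The task is to recover the medium from these backscattering data. This article proves that, in three dimensions, echoes recorded for a finite time determine both the sound speed and the attenuation, with Lipschitz stability and without a smallness assumption. For simple media it is enough to move the transducer over any strictly convex surface that is not real analytic. On an analytic surface, such as a sphere, the result uses finitely many additional positions. For non-trapping media whose rays do not cross themselves, and which may have arbitrarily many caustics, the transducer is moved in an arbitrarily thin shell.
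\end{abstract}

\section{Introduction}
Monostatic sonar, single element ultrasound scanners and zero-offset seismic surveys place the source and the receiver at the same point. The recorded echo is usually interpreted by assuming that the large scale part of the sound speed is known, so that arrival times can be converted into distances. Recovering the whole speed is harder. The unknown coefficient determines the rays along which the signal travels, and there is no receiver on the other side of the object to measure travel times.

Let $B$ be the open unit ball in $\RR^3$. By a \emph{medium} we mean a pair $\med=(c,a)$ of smooth functions on $\RR^3$, the sound speed $c>0$ and the attenuation $a\geq0$, with $c=1$ and $a=0$ outside $B$. The wave $u(x,z,t)$ emitted from a point $x$ with $|x|>1$ solves
\begin{equation}\label{E:wave}
\left\{\begin{array}{ll}
c^{-2}(z)u_{tt}+a(z)u_t-\Delta_z u=\delta(z-x)\delta(t), & z\in\RR^3,\ t\in\RR,\\
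u=0, & t<0.
\end{array}\right.
\end{equation}
Let $u_0$ be the solution for the medium $(1,0)$. The \emph{echo} is the scattered wave at the source, integrated once in time:
\[
E_\med(x,t)=\int_{-\infty}^t (u-u_0)(x,x,s)\,ds .
\]
The integration loses no information and makes $L^2$ the natural norm for the data. The problem is to invert the map $\med\mapsto E_\med|_{\Sigma\times(0,T)}$, where $\Sigma$ is the set of transducer positions. When $\Sigma$ is a surface, the data and the unknowns both depend on three variables.

For a potential in place of $(c,a)$, with $\Sigma$ a sphere, this is the point source backscattering problem of Rakesh and Uhlmann \cite{RU2}. They proved uniqueness when the difference of the potentials has controlled angular derivatives, and Bl{\aa}sten \cite{Bl} proved logarithmic stability under the same condition. A convex support is recovered under a sign condition in \cite{HZZZ}. For the sound speed, the closest results concern far field backscattering. Stefanov and Uhlmann \cite{SU97} proved uniqueness for speeds close to a constant, and stability estimates in that regime are given in \cite{Wang,SU09,Far}. Uniqueness for general media is described as open in \cite{GL,LL}. The linearization about a known background is a generalized Radon transform \cite{Bey}, whose inversion suffers from artifacts when there are multiple ray paths \cite{NS}.

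Here we treat the nonlinear point source problem without a smallness assumption, and we recover $c$ and $a$ together. If echoes are known for \emph{all} time on an open set, uniqueness follows from a classical low frequency argument, due in substance to M.~Riesz \cite{Riesz} and Lavrent'ev \cite{Lav}. That argument rests on analytic continuation and by itself gives no useful stability. The contribution of this article is that a finite time suffices, uniformly over compact classes of media, and that the recovery is Lipschitz stable. To our knowledge no such estimate was known for large variations of the speed. We do not settle the case of a sphere with no additional positions, nor the far field problem.

Section \ref{S:rays} introduces two conditions on the rays and writes the difference of two echoes as a linear operator applied to the difference of the media. The main theorem and its proof occupy Section \ref{S:main}. Section \ref{S:examples} gives media and surfaces to which it applies, and Section \ref{S:remarks} discusses its limits.

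A survey of earlier work on backscattering for potentials is contained in \cite{RU1}.

\section{Ray conditions and the echo operator}\label{S:rays}
This section collects the geometric hypotheses, the facts from geometric optics that we use, and an exact identity for the data.

\subsection{Ray conditions}\label{SS:rays}
A \emph{ray} is a unit speed geodesic of the metric $c^{-2}dz^2$. Outside $B$, rays are straight lines.

\begin{definition}
A medium is non-trapping if every ray tends to infinity in both directions. It is loop-free if no ray passes twice through the same point.
\end{definition}

These conditions allow conjugate points, and they allow two points to be joined by many rays.

\begin{definition}
Let $\Omega\supset\bar B$ be a bounded convex domain whose boundary is smooth and has positive definite second fundamental form. A medium is simple in $\Omega$ if it is non-trapping and any two points of $\bar\Omega$ are joined by exactly one ray in $\bar\Omega$, along which they are not conjugate.
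\end{definition}

By convexity, a ray that leaves $\bar\Omega$ never returns, and a ray issued from $\bar B$ crosses $\partial\Omega$ transversally. The rays describe the singularities of the solution of \eqref{E:wave} as follows.

\begin{theorem}[{see \cite{DH} and \cite[Chapters 25, 26]{Hor}}]\label{T:GO}
Consider $u(x,z,t)$ on the set where $|x|>1$ and $z\neq x$.
\begin{itemize}
\item[(a)] The wave front set of $u$ consists of the points
\[
(x,z,t;\,k\xi,\,k\eta,\,-k),\qquad k\in\RR\setminus\{0\},\ t>0,
\]
where $\gamma$ is a ray with $\gamma(0)=x$ and $\gamma(t)=z$, and $\xi=-\dot\gamma(0)$, $\eta=c^{-2}(z)\dot\gamma(t)$.
\item[(b)] Suppose that $z_0=\gamma(t_0)$ is not conjugate to $x_0=\gamma(0)$ along $\gamma$. The rays close to $\gamma|_{[0,t_0]}$ define a smooth travel time $\tau(x,z)$ near $(x_0,z_0)$. There is a classical symbol $\alpha(x,z,k)$ of order $0$, supported in as small a neighborhood of $(x_0,z_0)$ as we wish and elliptic at that point for both signs of $k$, with the following property. If
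\[
v(x,z,t)=\frac{\vartheta(t)}{2\pi}\int e^{ik(\tau(x,z)-t)}\alpha(x,z,k)\,dk,
\]
where $\vartheta\in C_0^\infty(0,\infty)$ equals $1$ near the range of $\tau$, then the rays sufficiently close to $\gamma|_{[0,t_0]}$ do not contribute to the wave front set of $u-v$.
\end{itemize}
\end{theorem}

We need this construction to be uniform along a sequence $\med^j\to\med$ converging in $C^\infty$. On a bounded time interval the parametrix is a composition of a fixed number of short time parametrices. Their phases solve eikonal equations and the terms of their amplitudes solve transport equations, so all of these converge in $C^\infty$. The sequence is bounded in every $C^m$, and hence the asymptotic sums can be formed with the same cut-offs for all $j$. The smooth errors then converge in $C^\infty$, and so do the corrections that remove them, by energy estimates.

Consequently, using one cut-off in $(x,z)$ for all $j$, we have $\tau^j\to\tau$ in $C^\infty$ and $\alpha^j\to\alpha$ as symbols. Moreover, over compact sets,
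\begin{equation}\label{E:conv}
u^j\to u,\qquad v^j\to v,\qquad u^j-v^j\to u-v\qquad\text{in }\mathcal D'_\Gamma ,
\end{equation}
where in each case $\Gamma$ is any closed conic neighborhood of the wave front set of the limit, and finitely many $j$ are discarded. The space $\mathcal D'_\Gamma$ is defined in \cite[Section 8.2]{Hor}.

\subsection{The echo operator}\label{SS:echo}
For $\operatorname{Im}k>0$, the function $G(x,z;k)=\int e^{ikt}u(x,z,t)\,dt$ is the symmetric kernel of
\[
R(k)=P(k)^{-1},\qquad P(k)=-\Delta-k^2c^{-2}-ika .
\]
With $s=-ik$ one has
\[
\operatorname{Re}\big(\bar s\,(P(k)w,w)\big)=\operatorname{Re}s\,\big(\|\nabla w\|^2+|s|^2\|c^{-1}w\|^2\big)+|s|^2(aw,w).
\]
Therefore $\|R(k)\|_{L^2\to L^2}\leq C/(|k|\operatorname{Im}k)$. If $G_0=e^{ik|x-z|}/(4\pi|x-z|)$, then
\[
G(x,\cdot\,;k)=G_0(x,\cdot\,;k)+R(k)\big[(k^2(c^{-2}-1)+ika)\,G_0(x,\cdot\,;k)\big].
\]
The last term lies in $H^2(\RR^3)$, with norm polynomially bounded in $k$. Its value at $z=x$ is thus defined, and this defines the echo as a distribution in $t$.

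Let $x$ range over a compact subset of $\RR^3\setminus\bar B$, and let $\chi\in C_0^\infty(\RR^3)$ vanish near this set and equal $1$ near $\bar B$. The formulas above give
\begin{equation}\label{E:H2}
\|\chi\,G(x,\cdot\,;k)\|_{H^2}\leq C|k|^3,\qquad \operatorname{Im}k\geq1,
\end{equation}
locally uniformly in the medium. By the resolvent identity, $\chi G(x,\cdot\,;k)\in H^2$ depends continuously on $x$ and on the medium.

Now take two media $\med_1,\med_2$. Let $\XX^s$ be the Hilbert space of pairs $f=(p,b)\in H^s(\RR^3)\times H^{s-1}(\RR^3)$ supported in $\bar B$. We define $Af(x,\cdot)$ by its Fourier--Laplace transform:
\begin{equation}\label{E:A}
\int e^{ikt}Af(x,t)\,dt=\big\langle ikp-b,\;G_1(x,\cdot\,;k)\,G_2(x,\cdot\,;k)\big\rangle .
\end{equation}
Since $H^2(\RR^3)$ is an algebra, this makes sense for $f\in\XX^0$. Equivalently, with $*$ denoting convolution in time,
\begin{equation}\label{E:K}
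Af(x,t)=-\int\big(\partial_tK(x,z,t)\,p(z)+K(x,z,t)\,b(z)\big)\,dz,\qquad K=u_1*u_2 .
\end{equation}
By finite speed of propagation, $Af(x,t)=0$ for $t<2(|x|-1)$. The identity $R_1-R_2=R_1(P_2-P_1)R_2$, divided by $-ik$, gives
\begin{equation}\label{E:identity}
E_{\med_1}-E_{\med_2}=Af\qquad\text{for}\qquad f=(c_1^{-2}-c_2^{-2},\;a_1-a_2).
\end{equation}
Identities of this kind are standard in backscattering; compare \cite{RU2,SU97}. No linearization is involved, because $A$ depends on both media.

Finally, suppose that $\med_i^j\to\med_i$ in $C^\infty$ for $i=1,2$, and that $f_j\to f$ weakly in $\XX^0$. Write $A_j$ for the operator of the pair $\med_1^j,\med_2^j$. We invert \eqref{E:A} on the line $\operatorname{Im}k=1$ and use \eqref{E:H2} with dominated convergence. For every $|x|>1$ and $\varphi\in C_0^\infty(\RR)$ this yields
\begin{equation}\label{E:weak}
\langle A_jf_j(x,\cdot),\varphi\rangle\longrightarrow\langle Af(x,\cdot),\varphi\rangle ,
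\end{equation}
and the limit is a continuous function of $x$.

\section{A stability estimate}\label{S:main}
We consider two measurement geometries.
\begin{itemize}
\item \emph{Surface.} Here $\Sigma=\partial\Omega$, and a medium is called admissible if it is simple in $\Omega$. We also fix any sequence of points $y_1,y_2,\dots$ that is dense in some small ball in $\Omega\setminus\bar B$.
\item \emph{Shell.} Here $\Sigma=\{\rho_1<|x|<\rho_2\}$ with $1<\rho_1<\rho_2$, and a medium is called admissible if it is non-trapping and loop-free.
\end{itemize}
For an admissible medium no ray returns to a transducer position, so the echoes are smooth. In general, the $L^2$ norm of a distribution that is not square integrable is understood to be infinite.

\begin{theorem}\label{T:main}
Let $\KK$ be a set of admissible media that is compact in $C^\infty$. There are constants $T,C,\ep>0$ and integers $m,N\geq0$ such that any two media $\med_1,\med_2$ within distance $\ep$ of $\KK$ in the $C^m$ norm satisfy
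\begin{multline}\label{E:main}
\|c_1-c_2\|_{L^2(\RR^3)}+\|a_1-a_2\|_{H^{-1}(\RR^3)}\leq C\,\|E_{\med_1}-E_{\med_2}\|_{L^2(\Sigma\times(0,T))}\\
+C\sum_{l=1}^N\|(E_{\med_1}-E_{\med_2})(y_l,\cdot)\|_{L^2(0,T)} .
\end{multline}
One can take $N=0$ in each of the following cases:
\begin{itemize}
\item $\Sigma$ is a surface that is not real analytic;
\item $\Sigma$ is a shell.
\end{itemize}
In particular, the echoes recorded up to time $T$ determine both $c$ and $a$ within this class of media.
\end{theorem}

The two media need not be close to each other, or to the homogeneous medium.

\medskip
\noindent{\bf Proof.}
We show that $A$ is injective on data known for all time, then that it is elliptic on a bounded time interval. The two facts are combined by a compactness argument of the kind used in control theory \cite{BLR}.

Call $Y\subset\RR^3\setminus\bar B$ a \emph{uniqueness set} if every real analytic function on $\RR^3\setminus\bar B$ that vanishes on $Y$ is zero. The first lemma is the low frequency argument mentioned in the introduction. It needs no condition on the rays.

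\begin{lemma}\label{L:low}
Let $\med_1,\med_2$ be any media, $Y$ a uniqueness set and $f\in\XX^0$. If $Af(x,\cdot)=0$ on $\RR$ for every $x\in Y$, then $f=0$.
\end{lemma}

\begin{proof}
We first show that a distribution $h$ supported in $\bar B$ is zero if
\begin{equation}\label{E:riesz}
\langle h,|x-\cdot|^{-2}\rangle=0\qquad\text{for }x\in Y .
\end{equation}
The left-hand side is real analytic in $x$, so it vanishes for all $|x|>1$. We apply powers of the Laplacian and use $\Delta|x|^{-n}=n(n-1)|x|^{-n-2}$. This gives $\langle h,|x-\cdot|^{-2l}\rangle=0$ for every $l\geq1$. On a compact subinterval of $(0,\infty)$, polynomials without constant term are dense in $C^\infty$. Hence $\langle h,F(|x-\cdot|)\rangle=0$ for every smooth $F$. Take $x=\rho\omega$ with $|\omega|=1$ and $F(r)=e^{i\lambda(r-\rho)}$, and let $\rho\to\infty$. We obtain $\hat h(\lambda\omega)=0$ for all $\lambda$ and $\omega$, so $h=0$.

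Now put $k=i\sigma$ with $0<\sigma\leq1$ in \eqref{E:A}. For $x\in Y$,
\begin{equation}\label{E:sigma}
\big\langle\sigma p+b,\;G_1(x,\cdot\,;i\sigma)\,G_2(x,\cdot\,;i\sigma)\big\rangle=0 .
\end{equation}
Here $P(i\sigma)=-\Delta+V$ with $0<V=\sigma^2c^{-2}+\sigma a\leq C\sigma$. By the comparison principle,
\[
\frac{e^{-\sqrt{C\sigma}\,|x-z|}}{4\pi|x-z|}\leq G_i(x,z;i\sigma)\leq\frac{1}{4\pi|x-z|}.
\]
Thus $G_i\to(4\pi|x-z|)^{-1}$ as $\sigma\to0$, uniformly for $z$ near $\bar B$. By interior elliptic estimates the convergence holds there with all derivatives. Letting $\sigma\to0$ in \eqref{E:sigma}, we see that $b$ satisfies \eqref{E:riesz}, and so $b=0$. We then divide \eqref{E:sigma} by $\sigma$ and obtain $p=0$ in the same way.
\end{proof}

The second lemma concerns high frequencies. It is applied only to pairs of media that approach each other.

\begin{lemma}\label{L:high}
Let $\med_1^j$ and $\med_2^j$ converge in $C^\infty$ to the same admissible medium $\med=(c,a)$. There are $T_0$ and $C$ such that, for all large $j$ and all smooth $f\in\XX^0$,
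\begin{equation}\label{E:high}
\|f\|_{\XX^0}\leq C\|A_jf\|_{L^2(\Sigma\times(0,T_0))}+C\|f\|_{\XX^{-1}} .
\end{equation}
\end{lemma}

\begin{proof}
Throughout, $z$ is restricted to a ball slightly larger than $B$ whose closure does not meet $\bar\Sigma$. Constants do not depend on $j$ or $f$. For $f=(p,b)$ set
\[
w_\pm=p\pm\Theta b,\qquad \Theta=2i\,c^{-1}(1-\Delta)^{-1/2}.
\]
Since $\|f\|_{\XX^0}\leq C(\|w_+\|_{L^2}+\|w_-\|_{L^2})$, it is enough to estimate $w_+$ and $w_-$. The two ends of a ray will give the two signs.

\smallskip
\emph{Step 1. Singularities of a convolution.}
Let $g_1,g_2$ be distributions in $(x,z,t)$, supported in $t\geq0$, whose wave front sets are contained in sets of the form given in Theorem \ref{T:GO}(a). In the variables $(x,z,t,s)$, the covectors of $g_1(x,z,s)$ have zero $t$-component, while those of $g_2(x,z,t-s)$ do not. The product of these distributions is therefore defined. Its covectors have $s$-component $k_2-k_1$, where we put $k_i=0$ if the $i$th factor contributes the zero covector. Integration in $s$ retains only those with $k_1=k_2\neq0$. Hence the wave front set of $g_1*g_2$ consists of points
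\begin{equation}\label{E:WF}
\big(x,z,t_1+t_2;\;k(\xi_1+\xi_2),\;k(\eta_1+\eta_2),\;-k\big),\qquad k\neq0,
\end{equation}
each produced by a pair of rays $\gamma_1,\gamma_2$ from $x$ to $z$, of lengths $t_1,t_2$. The last component is never zero, so $g_1*g_2$ can be restricted to $x\in\Sigma$. This replaces $\xi_1+\xi_2$ by its restriction to $T_x\Sigma$.

\smallskip
\emph{Step 2. Isolating one reflection.}
Fix $z_0\in\bar B$, $\zeta_0\in\RR^3\setminus\{0\}$ and a sign $\pm$. Follow the ray of $\med$ that leaves $z_0$ in the direction $\pm\zeta_0$ to a point $x_0\in\Sigma$ not conjugate to $z_0$. For a surface such a point exists by simplicity. For a shell it exists because the ray crosses the shell and conjugate points are isolated. Let $\gamma$ be the reversed ray, with $\gamma(0)=x_0$ and $\gamma(t_0)=z_0$. Put $\xi_0=-\dot\gamma(0)$ and
\[
\nu_0=\big(x_0,\,2t_0;\;\pm2\xi_0|_{T_{x_0}\Sigma},\;\mp1\big)\in T^*(\Sigma\times\RR).
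\]

We claim that the only pair of rays of $\med$ for which \eqref{E:WF} lies over $\nu_0$ is $\gamma_1=\gamma_2=\gamma|_{[0,t_0]}$.

For a shell, we must have $\xi_1+\xi_2=2\xi_0$. All three vectors have length one, so $\xi_1=\xi_2=\xi_0$. Thus $\gamma_1$ and $\gamma_2$ are initial segments of $\gamma$ with the same endpoint. As $\gamma$ does not cross itself, $t_1=t_2=t_0$.

For a surface, $\gamma_1=\gamma_2$ by simplicity, and so $t_1=t_2=t_0$. The unit vectors $\xi_1$ and $\xi_0$ both point out of $\Omega$ and have the same tangential part, so they are equal. This proves the claim.

Apply Theorem \ref{T:GO}(b) near $\gamma|_{[0,t_0]}$ to the media $\med_i^j$, obtaining $\tau_i^j$, $\alpha_i^j$ and $v_i^j$. We have
\begin{equation}\label{E:split}
K_j-v_1^j*v_2^j=v_1^j*(u_2^j-v_2^j)+(u_1^j-v_1^j)*u_2^j .
\end{equation}
By the claim, the corresponding expression for the limit medium has no wave front over $\nu_0$. Products, restrictions and integration are sequentially continuous in the spaces $\mathcal D'_\Gamma$. Taking the cones in \eqref{E:conv} thin enough, we conclude that \eqref{E:split} converges in a space $\mathcal D'_\Gamma$ whose cone misses a fixed conic neighborhood of $\nu_0$ and has nonzero time components.

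Let $Q$ be a pseudodifferential operator of order $0$ on $\Sigma\times\RR$ that is elliptic at $\nu_0$, has microsupport in that neighborhood, and has a kernel supported near $(x_0,2t_0)$ in both variables. When $Q$ or $Q\partial_t$ is applied to \eqref{E:split}, the result is a smooth kernel, bounded in $C^\infty$ uniformly for large $j$.

\smallskip
\emph{Step 3. The main term.}
Put $\phi_j=\tau_1^j+\tau_2^j$. Modulo smooth kernels,
\[
v_1^j*v_2^j=\frac1{2\pi}\int e^{ik(\phi_j(x,z)-t)}\alpha_1^j\alpha_2^j\,dk .
\]
Applying $Q$ multiplies the principal amplitude by the symbol of $Q$. By \eqref{E:K},
\begin{equation}\label{E:QA}
QA_jf(x,t)=\frac1{2\pi}\iint e^{ik(\phi_j(x,z)-t)}\beta_j(x,z,k)\big(ikp(z)-b(z)\big)\,dz\,dk ,
\end{equation}
up to smooth kernels and terms of the same form whose amplitudes are one order lower. The symbols $\beta_j$ have order $0$ and converge as $j\to\infty$. They vanish for $\pm k<0$ and are elliptic for $\pm k>0$ on a fixed neighborhood of $(x_0,z_0)$.

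Let $S=\Sigma$ in the surface case. In the shell case let $S$ be any sphere $|x|=r$ with $r$ close to $|x_0|$; all estimates below are uniform in $r$. In both cases $S$ is transversal to $\gamma$. Define
\[
F_jw(x,t)=\frac1{2\pi}\iint e^{ik(\phi_j(x,z)-t)}\,ik\,\beta_j(x,z,k)\,w(z)\,dz\,dk,\qquad (x,t)\in S\times\RR .
\]
The amplitude has order $1$, there is one phase variable, and both manifolds have dimension $3$. So $F_j$ is a Fourier integral operator of order $1+\frac12-\frac64=0$. Its canonical relation sends
\[
(z,\zeta)=(z,-k\nabla_z\phi_j)\qquad\text{to}\qquad\big(x,\phi_j;\;k\,d_x\phi_j|_{T_xS},\,-k\big).
\]

In the limit $\phi_j\to2\tau$, and $-\nabla_z\tau(x,z)$ is the initial covector at $z$ of the ray going to $x$. By transversality and the absence of conjugacy, the map from initial directions at $z$ to points of $S$ is a local diffeomorphism. Hence so is $(x,k)\mapsto-2k\nabla_z\tau$, and the limit relation is a canonical graph near $(x_0,z_0)$. This persists on a fixed neighborhood for large $j$, and we choose the supports of the $\alpha_i^j$ inside that neighborhood. At $(x_0,z_0)$, with $\pm k>0$, the covector $-2k\nabla_z\tau$ is a positive multiple of $\zeta_0$.

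We may now use the calculus for canonical graphs \cite[Section 25.3]{Hor}. The $F_j$ are uniformly bounded on $L^2$, and the terms omitted in \eqref{E:QA} are bounded in $L^2(S\times\RR)$ by $C\|f\|_{\XX^{-1}}$. On the canonical relation,
\[
\frac ik=\pm\frac{i\,|\nabla_z\phi_j|}{|\zeta|}\longrightarrow\pm\frac{2i}{c(z)|\zeta|},
\]
and the limit is the principal symbol of $\pm\Theta$. Since $ikp-b=ik\,(p+\frac ik\,b)$, it follows that
\begin{equation}\label{E:Fw}
\|QA_jf-F_jw_\pm\|_{L^2(S\times\RR)}\leq\ep_j\|f\|_{\XX^0}+C\|f\|_{\XX^{-1}},\qquad \ep_j\to0 .
\end{equation}

The operators $F_j^*F_j$ are pseudodifferential of order $0$, with uniformly bounded symbols, and they are uniformly elliptic on a fixed conic neighborhood of $(z_0,\zeta_0)$. Let $\Psi$ be an operator of order $0$, elliptic at $(z_0,\zeta_0)$ and with microsupport in this neighborhood. A microlocal parametrix for $F_j^*F_j$ gives
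\[
\|\Psi w\|_{L^2}\leq C\|F_jw\|_{L^2(S\times\RR)}+C\|w\|_{H^{-1}} .
\]
We combine this with \eqref{E:Fw}, and in the shell case we integrate the square of the result over a small interval of radii. If $T_0$ is so large that the kernel of $Q$ is supported in $0<t<T_0$, we obtain
\begin{equation}\label{E:micro}
\|\Psi w_\pm\|_{L^2}\leq C\|A_jf\|_{L^2(\Sigma\times(0,T_0))}+C\ep_j\|f\|_{\XX^0}+C\|f\|_{\XX^{-1}} .
\end{equation}

\smallskip
\emph{Step 4. Covering.}
For each sign, the elliptic sets of finitely many of the operators $\Psi$ cover all directions over $\bar B$, and hence all directions over a neighborhood of $\bar B$. We take $T_0$ large enough for all of them. Let $\chi$ be a cut-off supported in that neighborhood and equal to $1$ near $\bar B$. Then \eqref{E:micro} holds with $\chi w_\pm$ in place of $\Psi w_\pm$. Since $f$ is supported in $\bar B$ and the kernel of $(1-\Delta)^{-1/2}$ is smooth and rapidly decreasing off the diagonal,
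\[
\|(1-\chi)w_\pm\|_{L^2}\leq C\|f\|_{\XX^{-1}} .
\]
We add the estimates for the two signs. For large $j$ the term containing $\ep_j$ is absorbed by the left-hand side, and \eqref{E:high} follows.
\end{proof}

We next identify the uniqueness sets that are needed. A shell is one, and so is the set $\{y_1,y_2,\dots\}$. For surfaces we use the following result.

\begin{theorem}[{\cite[Chapter VI, Proposition 3.11]{Mal}}]\label{T:Mal}
A $C^\infty$ submanifold of $\RR^n$ of dimension $d$ that is contained in a real analytic set of dimension $d$ is a real analytic submanifold.
\end{theorem}

The zero set of a nonzero analytic function on the connected set $\RR^3\setminus\bar B$ has dimension at most two. Hence a smooth surface that is not real analytic is a uniqueness set.

Suppose now that Theorem \ref{T:main} is false. Then \eqref{E:main} fails for $T=C=m=j$ and $\ep=1/j$, for every $j$. Here we take $N=j$ if $\Sigma$ is an analytic surface and $N=0$ otherwise. Let $\med_1^j\neq\med_2^j$ be a pair for which it fails. By compactness of $\KK$, we may assume that $\med_i^j\to\med_i\in\KK$ in $C^\infty$. Let $f_j$ be the pair
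\[
\big((c_1^j)^{-2}-(c_2^j)^{-2},\;a_1^j-a_2^j\big)
\]
divided by its norm in $\XX^0$. That norm is comparable to the left-hand side of \eqref{E:main}, because the speeds are uniformly bounded above and below. By \eqref{E:identity},
\begin{equation}\label{E:contra}
\|f_j\|_{\XX^0}=1,\qquad \|A_jf_j\|_{L^2(\Sigma\times(0,j))}+\sum_{l=1}^{N}\|A_jf_j(y_l,\cdot)\|_{L^2(0,j)}\longrightarrow0 .
\end{equation}

Pass to a subsequence for which $f_j\to f$ weakly in $\XX^0$. By \eqref{E:weak}, Fatou's lemma and continuity in $x$, we have $Af(x,\cdot)=0$ on $\RR$ for every $x\in\Sigma$. If $\Sigma$ is an analytic surface, the same holds at every $y_l$. In all cases $Af$ vanishes on a uniqueness set, and Lemma \ref{L:low} gives $f=0$.

If $\med_1\neq\med_2$, then $f_j$ converges in norm to the normalized difference of the two limit media, which is not zero. Therefore $\med_1=\med_2$, and Lemma \ref{L:high} applies. The embedding $\XX^0\subset\XX^{-1}$ is compact, so $\|f_j\|_{\XX^{-1}}\to0$. Then \eqref{E:high} and \eqref{E:contra} give $1=\|f_j\|_{\XX^0}\to0$. This contradiction completes the proof of Theorem \ref{T:main}. \hfill$\Box$

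\section{Examples of media and surfaces}\label{S:examples}
The surface case covers arbitrarily small deformations of a sphere. Let $\rho>1$, and let $h\neq0$ be a smooth function on the unit sphere, supported in a small cap. For small $\delta\neq0$, the surface
\[
\{(\rho+\delta h(\omega))\,\omega:\ |\omega|=1\}
\]
is strictly convex and is not real analytic. Echoes on this one surface therefore determine both coefficients of a simple medium, with Lipschitz stability.

The shell case contains every medium with
\begin{equation}\label{E:grad}
|\nabla\log c|<1/2,
\end{equation}
whatever the attenuation and the higher derivatives of $c$ may be. Indeed, parametrize a ray $z(s)$ by Euclidean arc length. Its curvature is at most $|\nabla\log c|$ and vanishes outside $B$. Hence $(|z|^2/2)''=1+z\cdot z''>1/2$ along the whole ray. It follows that the ray tends to infinity in both directions and that its part in $B$ has length less than $3$. Its total curvature is thus less than $\pi$, so its tangent vectors lie in an open hemisphere. Some linear function is then strictly increasing along the ray, which cannot cross itself.

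Condition \eqref{E:grad} does not limit the number of caustics. Write $z=(z',z_3)$ and take
\[
c(z)=1+\delta\,\psi(z_3)\,h(z'/\delta).
\]
Here $\psi\in C_0^\infty(-\frac12,\frac12)$ satisfies $0\leq\psi\leq1$ and equals $1$ near $0$. The function $h\in C_0^\infty(\RR^2)$ satisfies $|\nabla h|\leq1/4$ and equals $\kappa|z'|^2/2$ near the origin, with $\kappa>0$. For small $\delta>0$ condition \eqref{E:grad} holds. The $z_3$-axis is a ray, and its Jacobi equation is $J''+\delta^{-1}\kappa\psi J=0$. The number of conjugate points on it tends to infinity as $\delta\to0$.

\section{Final Remarks and Conclusion}\label{S:remarks}
\begin{itemize}
\item For a sphere, Theorem \ref{T:main} does not show that $N=0$ is possible. Whether echoes on a sphere alone determine the medium remains open. The additional positions enter only through Lemma \ref{L:low}; the high frequencies are controlled by the data on the sphere.
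\item The quantities $T$, $C$ and $N$ come from a compactness argument, and we give no bounds for them. They depend on $\KK$ and on the measurement geometry.
\item In a shell, echoes that go out along one ray and return along another are separated from direct reflections by the strict inequality $|\xi_1+\xi_2|<2$. A ray that crosses itself defeats this separation, since a wave can be scattered at the crossing point and return along its incoming branch. This is the only use of the loop-free condition.
\item If the attenuation is known, then $b=0$ and $w_+=w_-=p$, so one end of each ray is enough in Lemma \ref{L:high}. The shell can then be replaced by any open subset of it that is met by every ray through $\bar B$, for each medium in $\KK$.
\end{itemize}
In summary, backscattering data recorded for a finite time determine the sound speed and the attenuation together, with Lipschitz stability and with no smallness assumption. This holds on non-analytic strictly convex surfaces for simple media, on analytic ones after adding finitely many positions, and in thin shells for non-trapping, loop-free media.

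\end{document}
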